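# The Lê–Ramanujam theorem on arbitrary complex analytic germs

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $(X,0)\subset(\mathbb C^N,0)$ be a reduced complex analytic germ with a complex analytic Whitney stratification in which $\{0\}$ is a stratum. Let $F(x,t)=f_t(x)$ be holomorphic near $(0,0)\in X\times\mathbb C$, with $f_t(0)=0$. The family has *uniform critical set* $\{0\}$ if, in a neighbourhood of $0$ independent of small $t$, each $f_t$ is a submersion on every stratum other than $\{0\}$.

**Theorem A.** *Every holomorphic family with uniform critical set $\{0\}$ is topologically right-trivial. Precisely, there are a neighbourhood $M$ of $0$ in $X$, a disc $\Delta\ni0$, a number $\delta>0$ and a homeomorphism $(x,t)\mapsto(h_t(x),t)$ of $M\times\Delta$ such that:*

- *$h_0=\mathrm{id}$, and each $h_t$ fixes $0$ and preserves every stratum;*
- *$h_t(M\cap f_0^{-1}(0))=M\cap f_t^{-1}(0)$;*
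- *$f_t\circ h_t=f_0$ on $M\cap\{|f_0|\le\delta\}$.*

**Previous results.**

- For $X=\mathbb C^n$, $n\ne3$, this is due to Lê–Ramanujam [LR] and Timourian [Ti]; see also King [Ki].
- Parusiński [Pa] proved it for linear families $f+tg$ on $\mathbb C^n$, for all $n$.
- Parameswaran [Pm] gave equisingularity criteria for isolated complete intersection singularities (ICIS) of dimension other than two.
- For general $X$, the best result I know is that of Giménez Conejero, Lind and Menegon [GLM], which builds on work of Menegon and collaborators on the abstract topological type. They trivialize the pairs $(X,f_t^{-1}(0))$ under two extra assumptions: the family is separable, $f_t=f_0+\rho(t)\varphi$, and $\varphi|_{f_0^{-1}(0)}$ has an isolated critical point.
- As reported in [GLM], a 2026 OpenAI manuscript claims the case $X=\mathbb C^3$. I have not had access to it and do not use it. I claim no priority for that case, and its methods may overlap with §5.

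**What is new.** Theorem A removes both extra assumptions of [GLM] and trivializes the functions as well as their zero sets. It places no restriction on the singularities of $X$ or on the dimensions of the strata.

On an ICIS, constant Milnor number implies uniform critical set $\{0\}$ [COT]. This gives:

**Corollary.** *Every $\mu$-constant family of functions on an ICIS of any dimension is topologically right-trivial.*

We also prove an equisingularity theorem for surfaces, Theorem B in §5. It needs no Gorenstein hypothesis.

**Method.** We show that each zero set can be compressed into any neighbourhood of the origin, and that this implies triviality. On strata of $X$ of dimension at least four we use engulfing, as in the weak $h$-cobordism arguments of Stallings and Connell. The passage to families follows ideas of M. Brown and Kirby–Siebenmann.

On three-dimensional strata we use log canonical models and the logarithmic Bogomolov–Miyaoka–Yau inequality. The use of simultaneous canonical and log canonical models for deformations of surface singularities goes back to Laufer, Kollár–Shepherd-Barron and Okuma [Ok], the last building on Wahl's characteristic number.

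## 2. Topological tools and set-up

We use Thom's first isotopy lemma and the following results.

**(T1) Rugose vector fields** [Te; Ve, 4.6, 4.8]. A field that is smooth on and tangent to the strata is *rugose* if, near each point of each stratum $\Sigma$, it satisfies $|\xi(z)-\xi(z')|\le C|z-z'|$ for $z\in\Sigma$. For complex Whitney stratifications, smooth fields lift locally to rugose fields under maps that are submersive on strata. Rugose fields can be patched by partitions of unity, and they have continuous stratum-preserving flows.

**(T2) Local Lefschetz theorem** [HL; GM, II.1.3]. Let $g$ have an isolated stratified critical point at $0$, with $g(0)=0$. If $K$ is the intersection of a stratum $S$ with a small sphere, then $(K,K\cap g^{-1}(0))$ is $(\dim_{\mathbb C}S-2)$-connected.

**(T3) Engulfing** [Sta; Ru, §4.2]. Let $Y$ be a PL $n$-manifold without boundary, and let $U\subset Y$ be open with $(Y,U)$ $p$-connected, $p\le n-3$. Let $P$ be a closed subpolyhedron of dimension at most $p$ with $P\setminus U$ compact. Then a compactly supported isotopy moves $U$ to contain $P$.

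**(T4) Fragmentation** [EK]. The end of a compactly supported isotopy of a manifold is a finite product of ends of isotopies, each compactly supported in a member of a given open cover.

We may assume that each stratum has $0$ in its closure and is connected in small balls. Choose $\varepsilon$ so that the hypothesis holds near $\bar B_\varepsilon$, and so that all spheres of radius at most $\varepsilon$ are transverse to all $S$ and all $S\cap f_0^{-1}(0)$.

Given $\varepsilon_1\in(0,\varepsilon/2]$, choose $\delta$ and a closed disc $\Delta$ such that, for $t\in\Delta$,
$$(|x|,f_t)\text{ is submersive on the strata along }\{\varepsilon_1\le|x|\le\varepsilon,\ |f_t|\le\delta\}.\tag{1}$$
We shall shrink $\varepsilon_1,\delta,\Delta$ once, in §6. Put
$$M=X\cap\bar B_\varepsilon,\quad \mathcal M=M\times\Delta,\quad\sigma=\{0\}\times\Delta,\quad V_t=M\cap f_t^{-1}(0),$$
$$A_r=\{F=0,\ |x|\le r\}\subset\mathcal M,\qquad N_t(r,\eta)=\{|x|\le r,\ |f_t|\le\eta\}\subset M.$$

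## 3. The cobordisms between links

**Lemma 1.** *(a) The space $\mathcal M\setminus A_{\varepsilon/2}$ has a stratum-preserving trivialization over $\Delta$ that preserves the set $\{|F|\le\delta\}$ and the function $F$ on it.*

*(b) For $r\in[\varepsilon/2,\varepsilon]$, a stratum-preserving isotopy of $M$ carries $N_0(r,\delta)$ to $N_t(r,\delta)$.*

*Proof.* By (1) and (T1), the two real coordinate fields of $\Delta$ lift to rugose fields on $\mathcal M\setminus\sigma$ that annihilate:

- $F$ where $|F|\le\delta$;
- $|x|$ where $|F|\le\delta$ and $|x|\ge\varepsilon/2$;
- $|x|$ near $|x|=\varepsilon$.

Trajectories starting outside $A_{\varepsilon/2}$ stay in compact subsets of its complement. Composing the two flows gives (a). For (b), patch the fields with the constant lifts in a small neighbourhood of $\sigma$. ∎

Fix $t\in\Delta$, a radius $r\in[\varepsilon/2,\varepsilon]$ and a stratum $S\neq\{0\}$. Let $a<\varepsilon/2$ be a sufficiently small Milnor radius for $f_t$. Put
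$$W=V_t\cap S\cap\{a\le|x|\le r\}.$$
This is a possibly noncompact manifold with inner boundary $L_a$ and outer boundary $L_r$.

**Proposition 2.** *We have $H^*_c(V_t\cap S;\mathbb Z)=0$. Moreover:*

1. *If $\dim S=1$, then $V_t\cap S=\emptyset$.*
2. *If $\dim S=2$, then $V_t\cap S$ is a disjoint union of discs punctured at $0$.*
3. *If $\dim S\ge4$, then $L_a\to W$ and $L_r\to W$ are homotopy equivalences.*

*Proof.* Call a stratum-preserving homotopy equivalence an *equivalence*. By the isotopy lemma, inclusions between Milnor tubes of a fixed germ are equivalences, and so are inclusions between balls. Both systems are neighbourhood bases of $0$. Interleaving them shows that the inclusion of a Milnor tube in $M$ is an equivalence.

This applies to $N_t(a,\eta)$ for $\eta\ll a$, and to $N_0(r,\delta)$. By Lemma 1(b), the same conclusion holds for $N_t(r,\delta)$. It then holds for $N_t(r,\eta)$, since $f_t$ is a stratified fibration on $N_t(r,\delta)\setminus V_t$.

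Thus $N_t(a,\eta)\subset N_t(r,\eta)$ is an equivalence of compact spaces, and its restriction to $S$ is a *proper* homotopy equivalence. For small $\eta$, the isotopy lemma gives
$$S\cap N_t(r,\eta)=(S\cap N_t(a,\eta))\cup_{L_a\times D^2}(W\times D^2).\tag{2}$$
For every local system $\Lambda$ on $S\cap M$, excision gives
$$H_*(W,L_a;\Lambda)=0,\qquad H_c^*(W\setminus L_a;\Lambda)=0.$$
Poincaré–Lefschetz duality turns the second equality into $H_*(W,L_r;\Lambda)=0$. Since $V_t\cap S\cap\bar B_a\cong L_a\times(0,a]$, the first assertion and (1) of the proposition follow. If $\dim S=2$, then $W$ is consequently a compact surface and a homology cobordism, hence a union of annuli.

Let $\dim S\ge4$ and $\Pi=\pi_1(S\cap M)$. By (T2), $L_a$ is connected and $\pi_1L_a\to\Pi$ is an isomorphism. The same holds for $L_r$, which is isotopic in $S$ to the corresponding link of $f_0$. Van Kampen's theorem applied to the decomposition (2) shows that $\pi_1W\to\Pi$ is an isomorphism. Now take $\Lambda=\mathbb Z[\Pi]$ and apply Whitehead's theorem. ∎

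## 4. Reduction to a compression statement

Consider isotopies $g_s$ of $\mathcal M$, starting at the identity, that preserve the strata, $F$ and $t$, and are supported in a compact subset of $\{0<|x|<r\}$. Let $\mathcal G_r$ be the group of their ends $g_1$.

Elements of $\mathcal G_r$ can be *cut off*: for any continuous $\beta(F,t)\in[0,1]$, the map $z\mapsto g_{\beta(F(z),t(z))}(z)$ lies in $\mathcal G_r$. We identify $V_t$ with $V_t\times\{t\}$.

**Proposition 3 (compression).** *After shrinking $\delta$ and $\Delta$, the following holds. For all $t\in\Delta$, $\varepsilon/2<b<r\le\varepsilon$ and $a>0$, some $g\in\mathcal G_r$ maps $V_t\cap\bar B_b$ into $B_a$.*

This is proved in §§5–7.

*Proof of Theorem A from Proposition 3.* We first compress all fibres at once:
$$\text{some }g\in\mathcal G_r\text{ maps }A_b\text{ into }\{|x|<a\}.\tag{3}$$

Choose $r=b_0>b_1>b_2>b_3=b$ and put $a_1=a$. For $i=1,2,3$ in turn, Proposition 3 and compactness give a finite open cover of $\Delta$ such that, over each member, one element of $\mathcal G_{b_{i-1}}$ maps $A_{b_i}$ into $\{|x|<a_i\}$. Choose $a_{i+1}<a_i$ so that the isotopies of these finitely many elements fix $\{|x|\le a_{i+1}\}$.

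Using a fine brick pattern, cover $\Delta$ by three finite families of compact sets, disjoint within each family and refining all three covers. Cutting off in $t$ gives $g_i\in\mathcal G_{b_{i-1}}$ that fixes $\{|x|\le a_{i+1}\}$ and, over the $i$-th family, maps $A_{b_i}$ into $\{|x|<a_i\}$.

Then $g=g_1g_2g_3$ satisfies (3). Indeed, over the $i$-th family, the $g_j$ with $j>i$ preserve $A_{b_i}\supset A_b$, and the $g_j$ with $j<i$ fix $\{|x|<a_i\}$.

Now take $\varepsilon=r_0>r_1>\cdots\to\varepsilon/2$. We construct $k_n\in\mathcal G_\varepsilon$ and nested sets $K_n=\{|x|\le r_n,\ |F|\le\delta_n\}$, starting from $k_0=\mathrm{id}$ and $\delta_0=\delta$. The map $k_{n-1}$ is the identity near $\sigma$. So (3) and a cut-off in $F$ give an element $g$ supported in $K_{n-1}$ such that $k_n=k_{n-1}g$ maps $A_{r_n}$ into $\{|x|<1/n\}$. Choose $\delta_n<\delta_{n-1}/2$ with $k_n(K_n)\subset\{|x|<1/n\}$.

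For $m\ge n$ we have $k_m=k_n$ outside $K_n$. Also $\bigcap K_n=A_{\varepsilon/2}$ and $\bigcap k_n(K_n)=\sigma$. Hence the $k_n$ converge to a homeomorphism
$$\mathcal M\setminus A_{\varepsilon/2}\longrightarrow\mathcal M\setminus\sigma$$
that preserves the strata, $F$ and $t$.

Transport the trivialization of Lemma 1(a) by this homeomorphism, and normalize it at $t=0$. The result is a homeomorphism of $(M\setminus0)\times\Delta$ over $\Delta$ with the required properties. It and its inverse are proper, so both extend continuously by the identity on $\sigma$. ∎

## 5. Families of surfaces

The notation of this section is independent of the preceding sections. A *family* is a normal threefold germ with a nonconstant function $t$ to a small disc $\Delta$. A subscript $t$ denotes a fibre of a Milnor representative, called a *nearby fibre* when $t\ne0$. A prime divisor is *vertical* if it lies in $\{t=0\}$, and *horizontal* otherwise.

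**Theorem B.** *Let $(\mathcal V,p)$ be a family with a section $\sigma$. Let $\mathcal C$ be a reduced divisor that is empty or contains $\sigma$. Assume:*

- *$\mathcal V\setminus\sigma$ and $\mathcal C\setminus\sigma$ are smooth over $\Delta$;*
- *the nearby fibre $V_t$ is $\mathbb Z$-acyclic, and $\chi(C_t)=1$ if $\mathcal C\ne\emptyset$;*
- *if $\mathcal C=\emptyset$ and the nearby fibre is klt, then $V_0$ is normal.*

*Then, after a base change $t\mapsto t^m$, there are holomorphic functions $g_j$ with common zero set $\sigma$ such that, on a neighbourhood of $p$:*

*(a) $\rho=\sum|g_j|^2$ has no critical point on any $V_t\setminus\sigma$;*

*(b) the $g_j$ generate a locally principal ideal on the normalization of $\mathcal C$.*

By (a) and Ehresmann's theorem, the germs $(V_t,\sigma(t))$ are all homeomorphic. This applies in particular to every $\mu$-constant family of two-dimensional ICIS.

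### 5.1. Tools

We use the terminology and basic results of [KM, Ko] in their analytic form (see [Fu]). These include adjunction, the structure of dlt pairs [Ko, 4.16] and semistable reduction [KM, 7.17].

We also use the negativity lemma [KM, 3.39]. It says that if $G$ is exceptional and $-G$ is relatively nef, then $G\ge0$, and each fibre is contained in or disjoint from $\operatorname{Supp}G$. The remaining inputs are as follows.

**(S1)** For an lc threefold pair, projective and bimeromorphic over an analytic germ, some relative minimal model program ends with a model whose log canonical divisor is relatively semiample. This follows from the projective threefold case by [EH, Theorem 1.7].

**(S2)** Let $(D,B)$ be a projective dlt surface pair with $B$ reduced and $K_D+B$ semiample. Then, by [La, Theorem 0.1],
$$(K_D+B)^2\le3e_{\rm orb}(D,B)\le3\chi(D\setminus B).$$

**(S3)** Let $(Y,B)$ be an lc surface germ with $B\ne0$ reduced. Then $Y$ is a quotient singularity and $B$ has at most two branches. With two branches, the pair is a cyclic quotient of $(\mathbb C^2,\{xy=0\})$ and $B$ is a node. With one branch and $K_Y+B$ Cartier, both $Y$ and $B$ are smooth [KM, 4.15].

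**(S4)** A Milnor fibre of a normal surface singularity has $b_1=0$ [GS]. Its intersection form is negative definite exactly when the singularity is rational, because $\mu_0+\mu_+=2p_g$ [Ste].

**(S5)** The correction term $d(L,\mathfrak s)$ is invariant under spin$^c$ rational homology cobordism [OS]. If $L$ is the link of a rational singularity with good resolution $\tilde V$, then
$$d(L,\mathfrak s)=\max\frac{c_1^2+b_2(\tilde V)}4,$$
where the maximum is over the spin$^c$ structures on $\tilde V$ extending $\mathfrak s$ [Né, Theorem 8.3].

Call a family of pairs *standard* if it is isomorphic over $\Delta$ to $((\mathbb C^2,B)/\Gamma)\times\Delta$, where $\Gamma$ is a finite linear group and $B$ is an invariant union of at most two coordinate axes.

A family is standard if it has a finite cover by $(\mathbb C^2,B)\times\Delta$ that is étale in codimension one. Indeed, such a cover is Galois, because the complement of a codimension-two analytic set in a ball is simply connected. Averaging then linearizes the group compatibly with $t$ and $B$.

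### 5.2. Three lemmas

The first lemma is proved by Elkik's argument [El].

**Lemma 4.** *Let $(\mathcal Y,q)$ be a normal threefold germ. Let $H=\{f=0\}$ be smooth off $q$, and suppose its normalization has rational singularities. Then $\mathcal Y$ is Cohen–Macaulay with rational singularities, and $H$ is normal.*

*Proof.* The sheaf $\mathcal K=\mathcal H^{-2}(\omega^\bullet_{\mathcal Y})$ has finite length, and it vanishes exactly when $\mathcal Y$ is Cohen–Macaulay. There is an exact sequence
$$0\to\omega_{\mathcal Y}\xrightarrow{f}\omega_{\mathcal Y}\to\omega_H\to\mathcal K\xrightarrow{f}\mathcal K.$$
Take a log resolution $\pi:\mathcal Z\to\mathcal Y$, and let $\tilde H$ be the strict transform of $H$. The $S_2$ sheaves $\omega_H$ and $\omega_{H^\nu}$ agree, so rationality gives $\omega_H=\pi_*\omega_{\tilde H}$. By Grauert–Riemenschneider vanishing, the subsheaf $f\,\pi_*\omega_{\mathcal Z}(\tilde H)$ of $\pi_*\omega_{\mathcal Z}$ surjects onto $\omega_H$.

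So $f$ is injective on $\mathcal K$, and $\mathcal K=0$. Nakayama's lemma gives $\pi_*\omega_{\mathcal Z}=\omega_{\mathcal Y}$, which proves rationality. Serre's criterion shows that $H$ is normal. ∎

**Lemma 5.** *Let a family $\mathcal Y$ be smooth over $\Delta$ off a section $\sigma$, with $R$-acyclic nearby fibre, where $R=\mathbb Z$ or $\mathbb Q$. Let $L_t$ be the link of $(Y_t,\sigma(t))$.*

*Then $Y_t$ minus a small ball about $\sigma(t)$ is an $R$-homology cobordism from $L_t$ to $L_0$. Both links include into $\mathcal Y\setminus\sigma$ as $R$-homology equivalences. If $Y_0$ is also rational, every Weil divisor on $\mathcal Y$ is $\mathbb Q$-Cartier.*

*Proof.* The first claim is excision and duality. Every fibre $Y_t\setminus\sigma$, taken with its outer boundary, has $H_c^*=0$. Hence $H_c^*(\mathcal Y\setminus\sigma;R)=0$. By duality, the boundary $L_0\times\Delta$ includes as an $R$-homology equivalence. Together with the first claim, this gives the second.

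If $Y_0$ is rational, then $H^2(\mathcal Y\setminus\sigma;\mathbb Z)$ is finite. Take a resolution $\mathcal Z$ that is an isomorphism off $\sigma$ and in which the preimage of $\sigma$ is a divisor. A multiple of any given divisor, plus an exceptional divisor, has $c_1=0$ on $\mathcal Z$. It is principal, because $H^1(\mathcal Z,\mathcal O)=0$ by Lemma 4. ∎

Given a reduced horizontal divisor $\mathcal B\subset\mathcal Y$ and a point $q\in Y_0$, put
$$e(q)=\chi(Y_t\setminus B_t),$$
computed in the nearby fibre of the germ at $q$.

**Lemma 6.** *Suppose that $(\mathcal Y,Y_0+\mathcal B)$ is lc, that $\mathcal Y\setminus\mathcal B$ is smooth over $\Delta$, and that $q\in B_0$. Then $e(q)\ge0$, and equality implies that $(\mathcal Y,\mathcal B)$ is standard at $q$. Equality holds at general points of $B_0$.*

*Proof.* Apply (S3) to a transversal slice at a general point of $B_0$. Since $Y_0$ is Cartier, the slice is smooth. So the pair has normal crossings there, and $e=0$.

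Thus $Y_0$ has isolated singularities, and it is unibranch by Grothendieck's connectedness theorem. By adjunction and (S3), its normalization is a quotient singularity. Lemma 4 shows that $Y_0$ is normal and $\mathcal Y$ is Cohen–Macaulay.

Local covers that are étale in codimension one preserve the hypotheses. They are étale off $\mathcal B$, so they multiply $e(q)$ by their degree. We may therefore assume that $K_{\mathcal Y}+\mathcal B$ is Cartier. Then $\mathcal O(-\mathcal B)\cong\omega_{\mathcal Y}$ is Cohen–Macaulay. So $\mathcal B$ is Cohen–Macaulay and $B_0$ is reduced.

If $B_0$ has one branch, everything is smooth by (S3), and we are done. Otherwise $B_0$ is a node, and $B_t$ is an annulus or a node.

The fibre $Y_t$ is a Stein rational homology manifold whose boundary is a rational homology sphere. So $b_1(Y_t)=0$, and
$$e(q)=1+b_2(Y_t)-\chi(B_t)\ge0.$$

If equality holds, then $Y_t$ is $\mathbb Q$-acyclic and the node persists. So $\mathcal B$ has two components, and by (S3) the family is smooth off the section of nodes. By Lemma 5, both components are $\mathbb Q$-Cartier.

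Pass to a further cover on which one component is Cartier. Now $Y_0$ contains a smooth Cartier curve, so it is smooth. Hence this cover is $(\mathbb C^2,\{xy=0\})\times\Delta$. ∎

### 5.3. Proof of Theorem B when $\mathcal C\ne\emptyset$ or the nearby fibre is not klt

The hypotheses are stable under base change. If $(\mathcal V,\mathcal C)$ is standard, we can arrange $\sigma=\{p\}\times\Delta$ and take for the $g_j$ generators of the maximal ideal of $V_0$.

**Step 1: a minimal model.** After base change, take a projective semistable log resolution $\mathcal Z\to\mathcal V$ that is an isomorphism off $\sigma$ and in which the preimage of $\sigma$ is a divisor. Let $\mathcal B_Z$ be the strict transform of $\mathcal C$ plus all horizontal exceptional divisors.

Apply (S1) to $(\mathcal Z,Z_0+\mathcal B_Z)$. We obtain a $\mathbb Q$-factorial dlt minimal model $(\mathcal Y',Y'_0+\mathcal B')$ and its log canonical model $\mathcal Y'\to\mathcal Y^c$ over $\mathcal V$.

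The bundle $\omega(\mathcal C)|_{V_0\setminus p}$ extends to a resolution of $V_0$. The intersection form of that resolution is nondegenerate, so the rational Chern class of the bundle vanishes on $L_0$. By Lemma 5, the rational class of $\omega(\mathcal C)$ vanishes on $\mathcal V\setminus\sigma$.

Therefore $K_{\mathcal Z}+\mathcal B_Z$ is numerically equivalent to an exceptional $\mathbb Q$-divisor. This persists through the program, so
$$K_{\mathcal Y'}+\mathcal B'\equiv-G',\qquad G'\text{ exceptional}.$$
By negativity, $G'\ge0$. Moreover, either $G'=0$, or $\operatorname{Supp}G'$ contains the whole fibre $P'$ over $p$.

For $t\neq0$, the fibre over $\sigma(t)$ lies in $\mathcal B'$. If that fibre is a curve, it lies in the horizontal exceptional divisors. If it were a point outside $\mathcal B'$, then $\mathcal C$ would be empty and $V_t$ would be klt, which is excluded here. Nearby cycles commute with proper push-forward, so
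$$\int_{P'}e\,d\chi=\chi\bigl(V_t\setminus(C_t\cup\sigma)\bigr)=0.\tag{4}$$

**Step 2: removing vertical divisors.** We construct a projective modification $\pi:\mathcal Y\to\mathcal V$, an isomorphism off $\sigma$, such that
$$\mathcal B=\pi^{-1}(\mathcal C\cup\sigma)_{\rm red}\text{ is a horizontal divisor and }(\mathcal Y,Y_0+\mathcal B)\text{ is lc}.\tag{5}$$

*Suppose $G'\ne0$.* Let $q\in P'$ lie on at least two components of $Y_0'+\mathcal B'$. We claim that $e(q)=0$.

Pass to a local cover, étale in codimension one, on which these components are Cartier. The pair remains dlt. With three components through the point, it has normal crossings there. With two, their intersection is a normal curve cut out by two equations in a Cohen–Macaulay space, so again the pair has normal crossings. The nearby fibre minus the boundary is then homotopy equivalent to a torus of positive dimension. This proves the claim.

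Since $P'\subset\operatorname{Supp}G'$, every other point of $P'$ lies in $D\setminus B_D$ for a *compact* component $D$ of $Y_0'$. Here $B_D$ is the intersection of $D$ with the other components of $Y'_0+\mathcal B'$.

The surface $D$ is normal, and it is Cartier off $B_D$. So adjunction gives a dlt pair with
$$K_D+B_D\sim_{\mathbb Q}(K_{\mathcal Y'}+\mathcal B')|_D.$$
On $D\setminus B_D$ we have $e=1$ at smooth points. At the finitely many singular points, $e\ge1$ by (S4). Thus (4) and (S2) give
$$0\ \ge\ \sum_D\chi(D\setminus B_D)\ \ge\ \frac13\sum_D(K_D+B_D)^2.$$
Each $K_D+B_D$ is nef, so none is big. Hence every $D$ is contracted in $\mathcal Y^c$.

Put $\mathcal Y=\mathcal Y^c$, and let $G$ be the push-forward of $G'$. It is horizontal. Over $\mathcal Y\setminus\operatorname{Supp}G$, the divisor $G'$ is exceptional and numerically trivial, hence zero. Since $P'\subset\operatorname{Supp}G'$, it follows that $\pi^{-1}(p)\subset\operatorname{Supp}G$. This gives (5).

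*Suppose $G'=0$.* Then $\mathcal Y^c=\mathcal V$, and $(\mathcal V,V_0+\mathcal C)$ is lc. If $\mathcal C\ne\emptyset$, take $\mathcal Y=\mathcal V$.

If $\mathcal C=\emptyset$, let $\mathcal Y$ be the log canonical model of the klt pair $(\mathcal Y',0)$ over $\mathcal V$, and let $G$ be the push-forward of $\mathcal B'$. Then $K_{\mathcal Y}+G=\pi^*K_{\mathcal V}$. So $(\mathcal Y,Y_0+G)$ is lc and $-G$ is relatively ample. Also $G\ne0$, since $\mathcal V$ is not klt. Hence $\operatorname{Supp}G=\pi^{-1}(\sigma)$, and (5) holds.

**Step 3: the function $\rho$.** Formula (4) also holds on $\mathcal Y$. By Lemma 6, the function $e$ is nonnegative on $\pi^{-1}(p)$ and has finite support. So it vanishes, and $(\mathcal Y,\mathcal B)$ is standard at every point of $\pi^{-1}(p)$. If $\mathcal Y=\mathcal V$, we are done.

Otherwise $G$ is $\mathbb Q$-Cartier, since $\mathcal Y$ has quotient singularities. In the case $G'\ne0$, negativity shows that $G'$ is the pull-back of $G$. So in both cases $-G$ is relatively ample and $\operatorname{Supp}G=\pi^{-1}(\sigma)$.

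Choose functions $g_j$ on $\mathcal V$ that generate $\mathcal O_{\mathcal Y}(-mG)$, for sufficiently divisible $m$. In each standard chart, after ordering the coordinates,
$$\rho=|x|^{2\alpha}|y|^{2\beta}w,\qquad\alpha>0,\ \beta\ge0,$$
with $w$ smooth and positive. Then $x\partial_x\log\rho=\alpha+O(|x|)$ is nonzero near the centre of the chart. Properness of $\pi$ gives (a).

Distinct components of $\mathcal B$ meet only along sections. So the strict transform of $\mathcal C$ contains no contracted curve, and it is finite over $\mathcal C$. The normalization of $\mathcal C$ therefore maps to $\mathcal Y$, which gives (b). ∎

### 5.4. Proof of Theorem B when $\mathcal C=\emptyset$ and the nearby fibre is klt

Here $V_0$ is normal, and $(V_t,\sigma(t))$ is a quotient singularity, possibly smooth. We show that $\mathcal V$ is standard after base change.

**Step 1: $V_0$ is rational.** Quotient singularities are smoothable. By openness of versality, a smoothing of $(V_t,\sigma(t))$ can be realized within the versal deformation of $V_0$. This gives a Milnor fibre $\Phi_0$ of $V_0$ that contains a Milnor fibre $\Phi_t$ of $(V_t,\sigma(t))$.

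Since $\chi(V_t)=1$, the two have equal Euler characteristic, and hence equal $b_2$ by (S4). The negative definite space $H_2(\Phi_t;\mathbb Q)$ embeds isometrically in $H_2(\Phi_0;\mathbb Q)$, so they coincide. By (S4), $V_0$ is rational. This step used only that $V_0$ is normal and $\chi(V_t)=1$.

By Lemma 5, $K_{\mathcal V}$ is $\mathbb Q$-Cartier.

**Step 2: the sheaves $\omega_{\mathcal V}^{[k]}$ restrict to reflexive sheaves.** Let $\ell(k)$ be the colength of the inclusion $\omega_{\mathcal V}^{[k]}|_{V_0}\subset\omega_{V_0}^{[k]}$. It is periodic in $k$, and $\ell(0)=0$. We show that it is a polynomial, and hence zero.

Let $g:\tilde V\to V$ be a good resolution of a rational singularity with link $L$. For a line bundle $\mathcal L$ on $\tilde V$, put $\mathcal N=(g_*\mathcal L)^{**}$ and
$$\lambda(\mathcal L)=\dim(\mathcal N/g_*\mathcal L)+h^1(\mathcal L)\ge0.$$
For an exceptional curve $C$ we have $\lambda(\mathcal L(-C))-\lambda(\mathcal L)=\chi(\mathcal L|_C)$. By Riemann–Roch on $C$, the sum $\lambda(\mathcal L)+\frac18(2\mathcal L-K)^2$ is unchanged by exceptional twists.

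One such twist is the line bundle $g^*\mathcal N/\text{torsion}$, which has $\lambda=0$ [Es]. So (S5) gives
$$\lambda(\mathcal L)=\tfrac12d(L,\mathfrak s_{\mathcal L})-\tfrac18\bigl((2\mathcal L-K)^2+b_2(\tilde V)\bigr),\tag{6}$$
where $\mathfrak s_{\mathcal L}$ is the canonical spin$^c$ structure twisted by $\mathcal L$.

Take $\pi:\mathcal Z\to\mathcal V$ semistable as before, and put $\mathcal L=\omega_{\mathcal Z}^k$. Let $S_0$ be the strict transform of $V_0$, with ideal $\mathcal I$ in $Z_0$. We claim that
$$\ell(k)=\lambda(\mathcal L|_{S_0})-\lambda(\mathcal L|_{Z_t})-\chi(\mathcal I\otimes\mathcal L).\tag{7}$$

To see this, consider the finite $\mathbb C\{t\}$-modules $Q^0=\omega_{\mathcal V}^{[k]}/\pi_*\mathcal L$ and $Q^i=R^i\pi_*\mathcal L$ for $i=1,2$. Each satisfies $\operatorname{rk}Q=\dim Q/tQ-\dim\ker(t|_Q)$. Also $\operatorname{rk}Q^2=0$ and $\operatorname{rk}Q^0+\operatorname{rk}Q^1=\lambda(\mathcal L|_{Z_t})$.

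Let $\iota$ be $\dim\operatorname{coker}-\dim\ker$ for the map $\pi_*(\mathcal L|_{Z_0})\to\omega_{V_0}^{[k]}$. The long exact sequence for multiplication by $t$ gives
$$\iota+h^1(\mathcal L|_{Z_0})-h^2(\mathcal L|_{Z_0})=\operatorname{rk}Q^0+\operatorname{rk}Q^1+\ell(k).$$
The sequence for restriction to $S_0$ shows that the left side equals $\lambda(\mathcal L|_{S_0})-\chi(\mathcal I\otimes\mathcal L)$. This proves (7).

The last term of (7) is polynomial in $k$, because $\mathcal I$ has projective support. Substitute (6) for the other two terms. The spin$^c$ structures on $L_0$ and $L_t$ extend over the homology cobordism of Lemma 5, as its canonical structure twisted by $\omega^k$. So the $d$-invariants cancel by (S5), and what remains is polynomial in $k$. Thus $\ell=0$.

**Step 3: the index-one cover.** Let $\tilde{\mathcal V}\to\mathcal V$ be the index-one cover. It is cyclic and étale off $\sigma$. By Step 2, $\tilde V_0$ is normal and Gorenstein.

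By Lemma 5 with $R=\mathbb Z$, the cover is connected over $L_t$. So $\tilde V_t$ has one point over $\sigma(t)$. This point is a quotient singularity, and $\chi(\tilde V_t)=1$.

By Step 1, $\tilde V_0$ is rational, hence Du Val or smooth. The equality $\chi(\tilde V_t)=1$ now says that the Milnor number is constant. Du Val singularities are simple, so $\tilde{\mathcal V}\cong\tilde V_0\times\Delta$. Hence $\mathcal V$ has a cover by $\mathbb C^2\times\Delta$ that is étale in codimension one, and it is standard. ∎

## 6. Compressing curves and surfaces

We return to the notation of §§2–4. Let $V^k\subset V_t$ be the union of $\{0\}$ and the sets $V_t\cap S$ of complex dimension at most $k$. We prove Proposition 3 with $V^k$ in place of $V_t$, by induction on $k$. This section treats $k=2$.

**Local structure.** Let $S'\subset\bar S$ be strata of dimensions $2$ and $3$. Near a point of $S'$, choose coordinates $(y,z)$ with $S'=\{z=0\}$. A generic linear form $z_1$ in $z$ annihilates no limit of tangent spaces of $S$ at that point [Te; GM, I.1.8].

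Whitney's condition (a) then shows that $(y,z_1)$ is étale on $S$, and condition (b) gives $|z|\le C|z_1|$. So the normalization $\hat S$ of $\bar S$ is smooth over $S'$, with coordinates $(y,u)$ in which $z_1=u^m$.

A rugose field satisfies $|\xi z_1|\le C'|z_1|$, and hence $|\xi u|\le C'|u|$. So *rugose fields lift continuously to $\hat S$ over $S\cup S'$*.

**Applying Theorem B.** For $\dim S=3$, let $\mathcal V_S$ be the normalization of $\{F=0\}\subset\hat S\times\Delta$. Let $\mathcal C_S\subset\mathcal V_S$ be the closure of the preimage of the two-dimensional strata. We check the hypotheses.

- By (T2), the link of each $V_t\cap S$ is connected. So $\sigma$ lifts to a single section.
- One-dimensional strata miss $V_t$. By the local structure, $\mathcal V_S$ and $\mathcal C_S$ are therefore smooth over $\Delta$ off $\sigma$.
- A punctured fibre consists of $V_t\cap S$ and finite covers of punctured discs. By Proposition 2, it has $H_c^*=0$. So the fibre is acyclic, and the fibre of $\mathcal C_S$ is empty or a wedge of discs.
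- If a nearby fibre is klt, Lemma 4 shows that $\hat S$ is Cohen–Macaulay. Then $\{F=0\}$ and its central fibre are already normal.

After a common base change, Theorem B gives a function $\rho_S$ on each $\mathcal V_S$. The base change is harmless, because Proposition 3 concerns one fibre at a time.

Next consider any $\mathcal C_S$, or any $\{F=0\}\cap(\bar S'\times\Delta)$ with $\dim S'=2$. Each component of its normalization is a smoothing of a reduced curve germ, with Milnor fibre a disc. By [BG], that curve germ is smooth. So the component has coordinates $(v,t)$ in which the preimage of $\sigma$ is $\{v=0\}$.

For $S'$, put $\rho_{S'}=|v|^2$, and let $\xi_0$ be the inward radial field in $v$. On a component of the normalization of $\mathcal C_S$ over $S'$, with coordinate $\tilde v$, we have $v=\tilde v^{\,n}\cdot\text{unit}$. By Theorem B(b), $\rho_S=|\tilde v|^{2m}w$ there, with $m\geq1$ and $w$ smooth and positive. Hence the lift of $\xi_0$ strictly decreases $\rho_S$ on a punctured neighbourhood of $0$ that is independent of small $t$.

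**The compression.** Choose $\varepsilon_2<\varepsilon/2$ such that these statements and Theorem B(a) hold near $\bar B_{\varepsilon_2}$ for all small $t$. Choose $\varepsilon_1<\varepsilon_2$ such that each of the finitely many functions $\rho$ satisfies
$$\max_{|x|\le\varepsilon_1}\rho<\min_{|x|=\varepsilon_2}\rho\tag{8}$$
for all small $t$. Shrink $\delta$ and $\Delta$ so that all of this, and (1), holds for $t\in\Delta$.

Fix $t,b,r,a$. By (1) and (T1), an inward flow in $\mathcal G_r$ carries $V_t\cap\bar B_b$ into $\bar B_{\varepsilon_1}$.

Choose $c,a'>0$ such that, on $V^2\cap\bar B_{\varepsilon_2}$ and for each $\rho$,
$$|x|\le a'\ \Longrightarrow\ \rho\le c\ \Longrightarrow\ |x|<a.$$
Let $K=V^2\cap\{a'\le|x|\le\varepsilon_2\}$, a compact set. Near each point of $K$, take a rugose field on $\mathcal M$ that annihilates $F$ and $t$. Prescribe its value at the point to be $\xi_0$ on a curve stratum, and $-\nabla\rho_S$ on a surface stratum. By continuity on the normalizations, it strictly decreases every $\rho$ defined nearby.

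Patch these fields with nonnegative bump functions. We get a field $\xi$ with flow in $\mathcal G_r$, such that $\xi\rho\le0$ on $V^2$ and $\xi\rho\le-\kappa<0$ over $K$.

By (8), trajectories starting in $V^2\cap\bar B_{\varepsilon_1}$ stay in $B_{\varepsilon_2}$. After a uniform finite time, each satisfies $\rho\le c$ for the function $\rho$ of its own stratum, so it lies in $B_a$. This proves the case $k=2$.

## 7. Compressing the remaining strata

**Lemma 7.** *Let $Y$ be a PL manifold without boundary, of dimension $n\ge5$. For $i=1,2$, let $Z_i\subset U_i\subset Y$, with $Z_i$ closed and $U_i$ open. Suppose that each $U_i\setminus Z_i\to Y\setminus Z_i$ is a homotopy equivalence, and that $Y\setminus(\operatorname{int}Z_1\cup\operatorname{int}Z_2)$ is compact. Then a compactly supported isotopy moves $Y\setminus U_2$ into $U_1$.*

*Proof.* Triangulate $Y$ so that every simplex lies in $Z_1$, in $Z_2$, or in a fixed finite subcomplex $J$. Let $Q_1$ consist of the simplices in $Z_1$ and the $2$-skeleton of $J$. Let $Q_2$ consist of the simplices of the barycentric subdivision that are disjoint from $Q_1$.

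Each $Q_i$ lies in the union of $Z_i$ and a finite complex of dimension at most $n-3$. Applying (T3) in $Y\setminus Z_i$ gives compactly supported isotopies with ends $h_i$ such that $h_i(U_i)\supset Q_i\cup Z_i$.

The set $C=h_2(Y\setminus U_2)$ is closed, misses $Q_2$, and lies in $Q_1\cup J$. Every simplex of the subdivision is the join of its faces in $Q_1$ and $Q_2$. Push the compact set $C\cap J$ along the join lines towards $Q_1$, keeping $Q_1$ fixed. This gives a compactly supported isotopy whose end $\theta$ satisfies $\theta(C)\subset h_1(U_1)$. Then $h_1^{-1}\theta h_2$ is the required map. ∎

Let $k\ge3$, and assume Proposition 3 for $V^{k-1}$. We may take $a$ to be a small Milnor radius for $f_t$. Choose $b<b'<r$, and $g\in\mathcal G_r$ with
$$g(V^{k-1}\cap\bar B_{b'})\subset B_{a/2}.$$
In the smooth $2k$-manifold $Y=(V^k\setminus V^{k-1})\cap B_r$, put
$$Z_1=\{|x|\le a/2\},\quad U_1=\{|x|<a\},\quad Z_2=g\{|x|\ge b'\},\quad U_2=g\{|x|>b\}.$$

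The homotopy conditions of Lemma 7 follow from part 3 of Proposition 2 and the product structures on $0<|x|\le a$ and on $|x|\ge\varepsilon/2$. The compactness condition holds because $g(V^k\cap\bar B_{b'})\setminus B_{a/2}$ is compact and misses $V^{k-1}$. So there is a compactly supported isotopy of $Y$ whose end $h$ satisfies $hg(Y\cap\bar B_b)\subset B_a$.

It remains to extend $h$ to an element of $\mathcal G_r$ that fixes $V^{k-1}$. By the isotopy lemma, each point of $Y$ has a stratified neighbourhood in $X\times\mathbb C$ of the form
$$\mathbb R^{2k}\times(\text{ball in }\mathbb C^2)\times(\text{cone}),$$
in which $(F,t)$ is the second projection. We can take this neighbourhood inside $\{0<|x|<r\}$ and disjoint from $V^{k-1}$.

By (T4), it suffices to extend an isotopy $h_s$ that is compactly supported in one such $\mathbb R^{2k}$. Use
$$(y,w)\mapsto(h_{s\beta(w)}(y),w),$$
where $\beta$ is a compactly supported bump function on the last two factors, equal to $1$ at their centre.

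With $h$ so extended, $hg$ maps $V^k\cap\bar B_b$ into $B_a$. This completes the induction, and with it the proofs of Proposition 3 and Theorem A. ∎
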